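\documentclass[reqno]{amsart}
\usepackage{amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{{\sf E}}
\newcommand{\sF}{{\sf F}}
\newcommand{\sP}{{\sf P}}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jump}[1]{[\![#1]\!]}

\begin{document}

\title[Two-Phase Flows with Phase Transitions]
{On the Regularity of Incompressible Two-Phase Flows with Phase Transitions:\\
Smoothness at Almost Every Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
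We consider incompressible two-phase flows with phase transitions, surface tension and equal densities on a torus of dimension two or three, with the thermodynamics linearized at the melting temperature. For arbitrary data of finite energy we obtain a global weak solution which is a $C^\infty$ classical solution on an open set of times of full measure. After a finite time its interface neither jumps nor changes topology. The same holds for the solutions of the Stefan problem with surface tension produced by Luckhaus' scheme.
\end{abstract}

\maketitle

{\small\noindent
{\bf Mathematics Subject Classification (2020):}\\
Primary: 35R35, 35B65, Secondary: 35Q30, 49Q20, 76D45, 80A22.\vspace{0.1in}\\
{\bf Key words:} Two-phase Navier-Stokes equations, Stefan problem, Gibbs-Thomson law, weak solutions, partial regularity, minimizing movements}

\section{Introduction}
This paper is concerned with large solutions of a sharp interface model for two incompressible phases which flow, conduct heat and transform into each other.

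Let $\TT$ be a flat torus of dimension $n\in\{2,3\}$, divided at time $t$ by an interface $\Gamma(t)$ into the phases $\Omega_1(t)$ and $\Omega_2(t)$. We write
\begin{itemize}
\item $u$ for the velocity, $\pi$ for the pressure, and $T=\nabla u+[\nabla u]^{\sf T}-\pi I$,
\item $\vt$ for the deviation of the temperature from the melting temperature,
\item $\nu$ for the outer normal of $\Omega_1(t)$, and $V_\Gamma$ for the normal velocity,
\item $H_\Gamma=-\dv_\Gamma\nu$ for the curvature, and $\jump{v}=v_2-v_1$ for jumps.
\end{itemize}
The problem reads
\begin{equation}\label{model}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla u-\dv T=0,\quad \dv u&=0&&\text{in }\TT\setminus\Gamma(t)\\
\partial_t\vt+u\cdot\nabla\vt-\Delta\vt&=0&&\text{in }\TT\setminus\Gamma(t)\\
\jump{u}=0,\quad\jump{\vt}=0,\quad\jump{T\nu}+H_\Gamma\nu&=0&&\text{on }\Gamma(t)\\
\vt+H_\Gamma&=0&&\text{on }\Gamma(t)\\
V_\Gamma-u\cdot\nu-\jump{\partial_\nu\vt}&=0&&\text{on }\Gamma(t).
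\end{aligned}\right.
\end{equation}
This is the model of Pr\"uss, Shibata, Shimizu and Simonett \cite{PSSS} and of Pr\"uss, Simonett and Zacher \cite{PSZ}, with its thermodynamics linearized at the melting temperature. The entropy is affine in $\vt$, and heat capacity, conductivity and viscosity are constants common to both phases. The entropy production, which is quadratic in the gradients, is left out of the heat balance. We have set all constants to one; other positive values only change the constants in the estimates. The system retains the Lyapunov functional
$$\sE=\frac12\int_\TT(|u|^2+\vt^2)\,dx+|\Gamma|.$$
Deleting the fluid equations and setting $u=0$ gives the classical {\em Stefan problem with surface tension}.

There are two theories for problems of this type. The first provides classical solutions for a short time or near equilibria; see \cite{EPS,PSSS,PSZ,PS,Rau}. For large data its global results are conditional. Thus \cite[Theorem 5.1]{PSZ} assumes that strong norms stay bounded and that the geometry does not degenerate. Such assumptions can fail: Meirmanov \cite{Mei} showed that even radial classical solutions of the Stefan problem may break down.

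The second theory provides global weak solutions. For the Stefan problem it goes back to Luckhaus \cite{Luc}; see also Almgren and Wang \cite{AW}, R\"oger \cite{Roe}, and Rossi and Savar\'e \cite{RS}. Related models with flow are treated by Hoffmann and Starovoitov \cite{HS} and by Abels and R\"oger \cite{AR}. In Luckhaus' solutions the interface is almost minimal, hence a $C^1$-hypersurface, at almost every fixed time. These results do not, however, give a single time interval on which the interface moves continuously. For the Mullins-Sekerka flow there is the weak-strong uniqueness principle of Fischer, Hensel, Laux and Simon \cite{FHLS}, which starts from a given smooth solution. We know of no result which produces classical solutions of \eqref{model}, or of the Stefan problem with surface tension, out of weak solutions with arbitrary data.

Our aim is to connect the two theories. We show in Theorem \ref{main} that every limit of a Luckhaus-type scheme for \eqref{model} is a smooth classical solution outside a closed null set of times, and is a strong solution for all large times. There is no smallness, symmetry or regularity assumption on the data, and no hypothesis on the solution. This is a counterpart of Leray's structure theorem \cite{Ler} for the Navier-Stokes equations. To our knowledge it is new also for the Stefan problem, in both dimensions.

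Two difficulties have no analogue in Leray's argument. First, the scheme minimizes globally, so the interface may jump however regular it is. Second, the dissipation $\int|\nabla\vt|^2$ is critical for $n=3$. Indeed, a temperature layer of unit amplitude and thickness $r$ along the interface has the natural width $\sqrt r$, and so its dissipation is of order $r^{(n-3)/2}$.

The paper is organized as follows. Section 2 contains the scheme, the main result and the construction of weak solutions. It follows \cite{Luc,RS}, with a transport step in the spirit of \cite{AR}. In Section 3 we prove a quantitative convexity inequality for the energy near an arbitrary configuration with $\vt\in H^1$. It is used in Section 4 to show that the dissipation does not concentrate at almost every time. In Section 5 we show that the scheme cannot jump and then quickly return to moderate dissipation, and we derive a second energy estimate. Smoothness is proved in Section 6. Differentiating the dissipation in time is a classical device, see Chen \cite{Chen}. Higher order estimates for a minimizing movement scheme were used, for regular data, by Julin and Niinikoski \cite{JN}. Separating times of large and of moderate dissipation is an idea that also appears in \cite{FHLS}.

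\section{Global Weak Solutions}
\noindent{\bf 1. Solution concepts.}
We write $\|\cdot\|_p$ for $L_p$-norms, $\|\cdot\|=\|\cdot\|_2$, and $(\cdot|\cdot)$ for the $L_2$ inner product. The subscript $\sigma$ means solenoidal. The operator $\Delta^{-1}$ acts on the mean-free part of its argument, and $\|f\|_{-1}=\|\nabla\Delta^{-1}f\|$ for $f$ of mean zero. Let $\chi$ be the characteristic function of $\Omega_1$, $P(\chi)$ its perimeter and $\Gamma$ its reduced boundary. We set
$$e=\vt+\chi,\qquad \sF=\tfrac12\|\vt\|^2+P(\chi),\qquad \sE=\tfrac12\|u\|^2+\sF,\qquad D=\|\nabla\vt\|^2 .$$
Fix data
\begin{equation}\label{data}
u^0\in L_{2,\sigma}(\TT),\qquad\vt^0\in L_2(\TT),\qquad\chi^0\in BV(\TT;\{0,1\}),
\end{equation}
with energy $\sE^0$, and let $\bar e$ be the mean value of $e^0=\vt^0+\chi^0$.

A {\em global weak solution} consists of $u,\vt\in L_\infty(\R_+;L_2)\cap L_{2,loc}([0,\infty);H^1)$ and $\chi\in L_\infty(\R_+;BV(\TT;\{0,1\}))$ with the following properties. The equations
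\begin{equation}\label{weak}
\begin{aligned}
&\partial_te+\dv(ue)=\Delta\vt,\qquad\dv u=0,\\
&\partial_tu+\dv(u\otimes u)-\Delta u+\nabla q=-\chi\nabla\vt
\end{aligned}
\end{equation}
hold in the sense of distributions, with initial values $e^0$ and $u^0$. The Gibbs-Thomson law
\begin{equation}\label{GT}
\int_\Gamma\dv_\Gamma Y=\int_\TT\chi\dv(\vt Y),\qquad Y\in C^1(\TT;\R^n),
\end{equation}
holds for a.e.\ $t$. Finally, $\sE(t)+\int_s^t(\|\nabla u\|^2+D)\le\sE(s)$ for a.e.\ $s<t$, and also for $s=0$ with $\sE(0)=\sE^0$.

We call a weak solution {\em strong} on an open interval $I$ if two conditions hold. The $\Gamma(t)$, $t\in I$, are closed embedded $C^1$-hypersurfaces, possibly empty, depending continuously on $t$ in $C^1$. Locally in $I$, the functions $\partial_tu$, $\nabla^2u$, $\partial_t\vt$ are square integrable and $\partial_t\chi+u\cdot\nabla\chi$ has a square integrable density on the interface.

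We call it {\em smooth} on $I$ if the $\Gamma(t)$ form a $C^\infty$-family of such hypersurfaces, $u,\pi,\vt$ are $C^\infty$ in $(t,x)$ up to the interface from both sides, and \eqref{model} holds pointwise.

\medskip\noindent{\bf 2. The scheme.}
Let $\tau>0$, and let $J$ be convolution with an even mollifier of width $\tau^{1/16}$. Given step $k-1$, let $u^k\in H^1_\sigma$ be the solution of the linear problem
\begin{equation}\label{ustep}
\frac1\tau(u^k-u^{k-1}|\varphi)+(Ju^{k-1}\!\cdot\nabla u^k|\varphi)+(\nabla u^k|\nabla\varphi)=-\int_{\Gamma^{k-1}}\dv_\Gamma J\varphi,\quad\varphi\in H^1_\sigma .
\end{equation}
Let $X^k$ be the time-$\tau$ map of the flow of $b^k=Ju^k$. Let $\tilde\vt,\tilde\chi,\tilde e$ be the compositions of $\vt^{k-1},\chi^{k-1},e^{k-1}$ with $(X^k)^{-1}$. Then $(\vt^k,\chi^k)$ is any minimizer of
\begin{equation}\label{Gs}
G_s(\vt,\chi)=\sF(\vt,\chi)+\frac1{2s}\|\vt+\chi-\tilde e\|_{-1}^2,\qquad s=\tau,
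\end{equation}
among the pairs in $L_2\times BV(\TT;\{0,1\})$ for which $\vt+\chi$ has mean $\bar e$. Minimizers exist by the direct method. If $\bar e=1/2$, the pairs $(\vt,1)$ and $(\vt+1,0)$ give the same value, and we agree always to take the second.

We denote by $u_\tau,\vt_\tau,\chi_\tau,e_\tau,D_\tau$ the functions which take the values of step $k$ on $((k-1)\tau,k\tau]$. With $b^k=0$ this is Luckhaus' scheme for the Stefan problem, written as a minimizing movement.

\begin{theorem}\label{main}
Let $n\in\{2,3\}$ and let the data satisfy \eqref{data}. Every sequence $\tau\to0$ has a subsequence along which $(u_\tau,\vt_\tau,\chi_\tau)$ converges in $L_{2,loc}([0,\infty);L_2)$. Every such limit is a global weak solution of \eqref{model} and has the following properties.
\begin{itemize}
\item[{\bf (i)}] There is an open set $\mathcal R\subset(0,\infty)$, whose complement has measure zero, such that the solution is smooth on each component of $\mathcal R$.
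\item[{\bf (ii)}] There is $T_*<\infty$ such that the solution is strong on $(T_*,\infty)$.
\end{itemize}
The same assertions hold for the Stefan problem with surface tension.
\end{theorem}

For the Stefan problem one deletes all terms containing $u$ or $b^k$ in what follows.

\medskip\noindent{\bf 3. States.}
A {\em state} is a pair $(\vt,\chi)\in H^1\times BV(\TT;\{0,1\})$ such that $e$ has mean $\bar e$, \eqref{GT} holds, and
\begin{equation}\label{min}
\sF(\vt,\chi)\le\sF(e-\chi',\chi')\qquad\text{for all }\chi'\in BV(\TT;\{0,1\}).
\end{equation}
If $\bar e=1/2$ we also require $\chi\not\equiv1$. Let $\cS_M$ be the set of states with $\|\vt\|_{H^1}\le M$, with the topology of $L_2\times L_1$.

\begin{lemma}\label{states}
The interface of a state is a closed embedded $C^{1,1/4}$-hypersurface, possibly empty. The set $\cS_M$ is compact, and convergence in $\cS_M$ implies convergence of the perimeters and $C^1$-convergence of the interfaces. A state is determined by $e$, and the map $e\mapsto(\vt,\chi)\in\cS_M$ is uniformly continuous with respect to $\|\cdot\|_{-1}$.
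\end{lemma}
\begin{proof}
By \eqref{min}, $P(\chi)\le P(\chi')+\int_{\{\chi\ne\chi'\}}(|\vt|+\frac12)$. Hence $P(\chi)\le C(M)$. Since $H^1\subset L_6$, we also have $P(\chi)\le P(\chi')+C(M)r^{n-1/2}$ whenever $\chi'=\chi$ outside a ball of radius $r\le1$.

We use the regularity theory of Tamanini \cite{Tam}. In dimension $n\le7$, sets with this property have embedded $C^{1,1/4}$-boundaries. If a sequence of them, with a common constant, converges in $L_1$, then the perimeters converge, the boundaries converge in Hausdorff distance, and the normals converge along convergent sequences of boundary points. In particular, if the limit has no boundary, then neither have the late members of the sequence. So all defining conditions pass to limits, and $\cS_M$ is compact.

If two states have the same $e$, then $\chi-\chi'$ is an integer valued $H^1$-function, hence constant. If it is not zero, then $\chi,\chi'$ are the constants $0$ and $1$, and \eqref{min} gives $\|e\|=\|e-1\|$. This means $\bar e=1/2$, a case we have excluded. The last assertion now follows from compactness.
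\end{proof}

\noindent{\bf 4. Convergence.}
We pass to subsequences without changing notation.

\begin{proposition}\label{exist}
Along a subsequence the scheme converges to a global weak solution, and $(\vt,\chi)(t)$ is a state for a.e.\ $t$. The measures $D_\tau\,dt$ converge weakly$^*$ to a measure $\lambda$. With $W=(\chi u|\nabla\vt)$ we have, for $s<t$ outside a null set,
\begin{equation}\label{sharp}
\sF(t)+\frac12\lambda((s,t))+\frac12\int_s^tD\le\sF(s)+\int_s^tW .
\end{equation}
\end{proposition}
\begin{proof}
(a) Let $(\vt_s,\chi_s)$ minimize $G_s$, $0<s\le\tau$, with the above convention. Variation of $\vt$ gives
\begin{equation}\label{EL}
e_s-\tilde e=s\Delta\vt_s ,
\end{equation}
and variation of $\chi$ at fixed $e$ gives \eqref{min}. Next let $\chi'$ be the image of $\chi_s$ under the flow of a smooth field $Y$ at time $r$, and subtract the mean of $\chi'-\chi_s$ from $\vt_s$. We have $\|\chi'-\chi_s\|_{6/5}^2=o(r)$ and $L_{6/5}\subset H^{-1}$. So $G_s$ changes by
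$$P(\chi')-P(\chi_s)-(\vt_s|\chi'-\chi_s)+o(r).$$
This gives \eqref{GT}. Thus $(\vt_s,\chi_s)$ is a state.

(b) Suppose $\sE^{k-1}\le\sE^0+1$. Then $\|u^k\|\le C$ by \eqref{ustep}, and therefore
\begin{equation}\label{flow}
\|b^k\|_{C^2}\le C\tau^{-1/4},\qquad\nabla X^k=I+\tau\nabla b^k+O(\tau^{3/2}).
\end{equation}
Put $W^k=\int_{\Gamma^{k-1}}\dv_\Gamma b^k$. For $k\ge2$ this equals $(\chi^{k-1}b^k|\nabla\vt^{k-1})$, by \eqref{GT}. As $X^k$ preserves volume, $\sF(\tilde\vt,\tilde\chi)\le\sF^{k-1}+\tau W^k+C\tau^{3/2}$.

We use De Giorgi's variational interpolation, cf.\ \cite[Section 3.1]{AGS}. The function $g(s)=\min G_s$ is nonincreasing and bounded by $\sF(\tilde\vt,\tilde\chi)$. Where it is differentiable, $g'(s)=-\frac12\|\nabla\vt_s\|^2$ for every minimizer, by \eqref{EL}. Setting $\hat D_\tau((k-1)\tau+s)=-2g'(s)$, we get
\begin{equation}\label{Fk}
\sF^k+\frac\tau2D^k+\frac12\int_{(k-1)\tau}^{k\tau}\hat D_\tau\le\sF^{k-1}+\tau W^k+C\tau^{3/2}.
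\end{equation}
On the other hand, \eqref{ustep} gives $\frac12\|u^k\|^2+\tau\|\nabla u^k\|^2\le\frac12\|u^{k-1}\|^2-\tau W^k$. By induction, for each $t<\infty$ and small $\tau$,
\begin{equation}\label{apriori}
\sE_\tau(t)+\int_0^t\big(\|\nabla u_\tau\|^2+\tfrac12D_\tau+\tfrac12\hat D_\tau\big)\le\sE^0+1 .
\end{equation}

(c) We have $\tilde e-e^{k-1}=-\tau\dv(b^k\check e)$, where $\check e$ is the time average of the transported $e^{k-1}$. Since $\|b^k\check e\|\le\|b^k\|_6\|e^{k-1}\|_3$, it follows that
\begin{equation}\label{estep}
\|e^k-e^{k-1}\|_{-1}\le\tau\sqrt{D^k}+C\tau\|u^k\|_{H^1}(1+D^{k-1})^{1/4},\qquad k\ge2.
\end{equation}
The first step contributes $O(\tau^{1/2})$. Hence
\begin{equation}\label{hoelder}
\|e_\tau(t)-e_\tau(s)\|_{-1}\le C(|t-s|+\tau)^{1/4},\qquad|t-s|\le1,
\end{equation}
where $C$ depends only on $\sE^0$ and $\TT$. So $e_\tau\to e$ in $H^{-1}$, locally uniformly in time.

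By \eqref{apriori}, on a bounded time interval $(\vt_\tau,\chi_\tau)(t)$ belongs to $\cS_M$ outside a set of measure $O(M^{-2})$. Lemma \ref{states} shows that $(\vt_\tau,\chi_\tau)$ and $\sF_\tau$ converge in measure, hence a.e.\ along a subsequence. By Fatou's lemma the limit is a state for a.e.\ $t$. The Aubin-Lions lemma gives $u_\tau\to u$ and $Ju_\tau\to u$ in $L_{2,loc}(L_2)$, while $\check e\rightharpoonup e$ and $\nabla\vt_\tau\rightharpoonup\nabla\vt$. This suffices to obtain \eqref{weak} and the convergence of the time integrals of $W^k$.

Finally, $\|e_s-\tilde e\|_{-1}^2\le C\tau$. So Lemma \ref{states} gives $\liminf\hat D_\tau(t)\ge D(t)$ for a.e.\ $t$. Summing \eqref{Fk} and using Fatou's lemma, we obtain \eqref{sharp}. Adding the inequality for the kinetic energy gives the energy inequality.
\end{proof}

\section{Comparison of Nearby Configurations}
\noindent{\bf 1. Coordinates.}
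Throughout this section we fix a state $(\vt_*,\chi_*)$. There are a smooth closed hypersurface $\Sigma$ and smooth coordinates $(x,z)\in\Sigma\times(-a,a)$ on a neighborhood $U$ of $\Gamma_*$, with volume element $dx\,dz$, such that
$$\chi_*=1_{\{z<h_*(x)\}}\ \text{ in }U,\qquad h_*\in C^1(\Sigma),\quad|h_*|<a/20 .$$
To obtain them, take a smooth vector field transversal to $\Gamma_*$, let $\Sigma$ be a close smooth approximation of $\Gamma_*$, and reparameterize the flow lines by volume. If $\Gamma_*$ is empty, then so is $\Sigma$, and all terms on $\Sigma$ below are absent.

Let $\eta\le\min\{1,a/20\}$. A pair $(\vt,\chi)$, with $\vt\in H^1$ and $e$ of mean $\bar e$, is called {\em $\eta$-close} if
$$\chi=\chi_*\ \text{ off }U,\qquad\chi=1_{\{z<h\}}\ \text{ in }U,\qquad\|\vt-\vt_*\|+\|h-h_*\|_{C^1}\le\eta .$$
By Lemma \ref{states}, for given $M$ and $\eta$, a state in $\cS_M$ is $\eta$-close as soon as $\|e-e_*\|_{-1}$ is small enough. The constants $c,C>0$ in this section depend only on the fixed state and the coordinates.

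The area of a graph is $\sP(h)=\int_\Sigma A(x,h,\nabla h)\,dx$. Here $A$ is smooth, and its Hessian in the last variable is positive definite. We say that a pair satisfies the Gibbs-Thomson law {\em up to $\omega$} if
\begin{equation}\label{GTw}
\Big|\sP'(h)\varphi-\int_\Sigma\vt(x,h)\varphi\,dx\Big|\le\omega\|\varphi\|_{H^1},\qquad\varphi\in H^1(\Sigma).
\end{equation}
For states this holds with $\omega=0$: insert $Y=\varphi(x)\partial_z$, cut off in $z$, into \eqref{GT}.

We shall use the seminorm $[F]=\|\operatorname{ess\,sup}_{|z|\le a/2}|F(\cdot,z)|\,\|_{L_2(\Sigma)}$ and the inequalities
\begin{equation}\label{GN}
[F]^2\le C\|F\|\|F\|_{H^1},\quad\|\rho\|_3^3\le C\|\rho\|^2\|\rho\|_{H^1},\quad\|\rho\|_4^2\le C\|\rho\|\|\rho\|_{H^1},
\end{equation}
for functions $F$ on $\TT$ and $\rho$ on $\Sigma$. The last two hold because $\dim\Sigma\le2$.

\medskip\noindent{\bf 2. Interpolation.}
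Consider two $\eta$-close pairs $(\vt_0,\chi_0)$ and $(\vt_1,\chi_1)$. We write $\delta\vt=\vt_1-\vt_0$, and similarly $\delta\chi$ and $\delta e$. We set
$$\rho=h_1-h_0,\qquad E=\|\delta\vt\|+\|\rho\|_{H^1},\qquad\gamma=\|\delta e\|_{-1}.$$
Note that $\delta\chi$ is an average of single layers:
\begin{equation}\label{layer}
(\delta\chi|\varphi)=\int_0^1\!\!\int_\Sigma\rho(x)\,\varphi(x,h_0+s\rho)\,dx\,ds .
\end{equation}

\begin{lemma}\label{interp}
{\bf (i)} We have $\gamma+\|\nabla\Delta^{-1}\delta e\|_4\le CE$.

\noindent{\bf (ii)} Let $\Delta\psi=f+\delta\chi$ and $\|\nabla\psi\|+\|f\|+\|\rho\|_{H^1}\le Q$. Then
$$\|\rho\|^2+[\nabla\psi]^2\le C\big(\|\nabla\psi\|Q+Q^3\big).$$
\end{lemma}
\begin{proof}
(i) Functions in $W^1_{4/3}(\TT)$ belong to $L_2(\TT)$ and have traces in $L_{8/5}$ on the graphs in \eqref{layer}. Since $H^1(\Sigma)\subset L_{8/3}(\Sigma)$, the norm of $\delta e$ in $W^{-1}_4$ is at most $CE$.

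(ii) We may assume $\nabla\psi\neq0$. Let $w=w_0\|\nabla\psi\|/Q$, with a small fixed $w_0\le a/10$. Let $\zeta$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put
$$\varphi(x,z)=\rho(x)\,\zeta\Big(\frac{z-h_0(x)}{w+|\rho(x)|}\Big).$$
Then $(\delta\chi|\varphi)=\|\rho\|^2$. By \eqref{GN} and the bound on the slopes,
$$\|\varphi\|^2\le C\int_\Sigma\rho^2(w+|\rho|)\le C\|\rho\|^2(w+Q),\qquad\|\nabla\varphi\|^2\le C\big(Q^2+\|\rho\|^2/w\big).$$
We test the equation with $\varphi$ and use Young's inequality. This gives
$$\|\rho\|^2\le C\big(Q^2w+Q^3+\|\nabla\psi\|Q+\|\nabla\psi\|^2/w\big),$$
which is the assertion for $\rho$.

Next let $K_w$ denote mollification at scale $w$, and write
$$\nabla\psi=K_w\nabla\psi+(I-K_w)\nabla\Delta^{-1}f+(I-K_w)\nabla\Delta^{-1}\delta\chi .$$
By \eqref{GN}, the squared seminorms of the first two terms are at most $C\|\nabla\psi\|^2/w$ and $Cw\|f\|^2$.

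For the third term we use the theorem of Coifman, McIntosh and Meyer \cite{CMM}, see also \cite{Ver}. On a Lipschitz hypersurface, the nontangential maximal function of the gradient of a single layer potential is bounded in $L_2$ by the $L_2$-norm of the density. The constant depends only on the Lipschitz character. The lines $x=const$ are uniformly transversal to the graphs in \eqref{layer}, and the periodic Green function differs locally from the Newtonian kernel by a smooth function. Hence $[\nabla\Delta^{-1}\delta\chi]\le C\|\rho\|$, even if the supremum is taken over $|z|\le3a/4$.

A mollification at scale $w$ is dominated by an average in $x$ of this larger supremum. So the third term has seminorm at most $C\|\rho\|$, and (ii) follows.
\end{proof}

\noindent{\bf 3. Convexity.}
Define
$$\cB_{10}=\tfrac12\|\delta\vt\|^2+P(\chi_1)-P(\chi_0)-(\vt_0|\delta\chi),$$
and define $\cB_{01}$ by exchanging the two pairs. Then
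\begin{equation}\label{bregman}
\sF_1-\sF_0=(\vt_0|\delta e)+\cB_{10},\qquad\cB_{10}+\cB_{01}=(\delta\vt|\delta e).
\end{equation}
Let $\Lambda$ be the region between the two graphs, and put $I(\vt)=\int_\Lambda|\rho||\partial_z\vt|$. By H\"older's inequality and \eqref{GN},
\begin{equation}\label{I}
I(\vt)\le C\|\nabla\vt\|_{L_2(\Lambda)}\|\rho\|E^{1/2},\qquad I(\vt)\le C[\nabla\vt]\,\|\rho\|E .
\end{equation}

\begin{proposition}\label{convex}
Suppose that $(\vt_0,\chi_0)$ satisfies the Gibbs-Thomson law up to $\omega$.

\noindent{\bf (i)} We have $\cB_{10}\ge cE^2-C\|\rho\|^2-C\omega^2-I(\vt_0)$.

\noindent{\bf (ii)} There is $\ep_1>0$, and for each $\ep\in(0,\ep_1]$ there is $\eta(\ep)>0$, with the following property. If both pairs are $\eta(\ep)$-close and $\|\nabla(\vt_0-\vt_*)\|\le2\ep$, then
$$\cB_{10}\ge cE^2-C(\omega^2+\gamma^2)-C\min\{\ep^2\gamma,\ [\nabla\vt_0]^4\gamma^2\}.$$
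The constants $c,C$ do not depend on $\ep$, and no bound on $\nabla\vt_1$ is required.
\end{proposition}
\begin{proof}
(i) Taylor's formula gives
$$\sP(h_1)-\sP(h_0)-\sP'(h_0)\rho\ge c\|\nabla\rho\|^2-C\|\rho\|^2.$$
Integration along the lines $x=const$ gives $|(\vt_0|\delta\chi)-\int_\Sigma\vt_0(x,h_0)\rho\,dx|\le I(\vt_0)$. Now use \eqref{GTw} with $\varphi=\rho$.

(ii) Choose $\eta(\ep)$ so small that $E\le\ep$ and $\|\nabla\vt_*\|_{L_2(\{|z-h_*|\le\eta\})}\le\ep$. Then $\|\nabla\vt_0\|_{L_2(\Lambda)}\le3\ep$. Lemma \ref{interp}, with $\psi=\Delta^{-1}\delta e$ and $f=\delta\vt$, gives $\|\rho\|^2\le C(\gamma E+E^3)$.

If $\gamma\le E^2$, then $\|\rho\|^2\le CE^3$. By the first bound in \eqref{I}, $\|\rho\|^2+I(\vt_0)\le C\ep E^2$, which is absorbed if $\ep_1$ is small.

If $\gamma>E^2$, then $\|\rho\|^2\le C\gamma E$, and \eqref{I} gives
$$I(\vt_0)\le C\min\{\ep\gamma^{1/2}E,\ [\nabla\vt_0]\gamma^{1/2}E^{3/2}\}.$$
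Young's inequality completes the proof.
\end{proof}

\section{Convergence of the Temperature Gradients}
The next result excludes concentration of the dissipation at almost every time. It allows us to treat the critical case $n=3$.

\begin{proposition}\label{strong}
Along a subsequence, $\vt_\tau(t)\to\vt(t)$ in $H^1$ for a.e.\ $t>0$.
\end{proposition}
\begin{proof}
Since $ue\in L_{4/3,loc}(L_2)$, the function $e$ is locally absolutely continuous in $H^{-1}$. Almost every $s$ has the following properties:
\begin{itemize}
\item $(\vt,\chi)(s)$ is a state and $s$ is admissible in \eqref{sharp};
\item $s$ is a Lebesgue point of $D$ and $W$, and $d\lambda/dt$ exists at $s$;
\item $e$ is differentiable at $s$, with the derivative given by \eqref{weak}.
\end{itemize}
Fix such an $s$. There are admissible times $t_j\downarrow s$ at which $(\vt,\chi)$ is a state and $D(t_j)\le D(s)+1$.

We apply Proposition \ref{convex}(ii), with the state at time $s$ both as the fixed state and as the pair with index $0$. For each $\ep$, the state at $t_j$ is $\eta(\ep)$-close for large $j$, and $\gamma=O(t_j-s)$. Since $\ep$ is arbitrary, $\cB_{10}\ge-o(t_j-s)$. By \eqref{bregman} and \eqref{weak},
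\begin{align*}
\sF(s)-\sF(t_j)&\le-(\vt(s)|e(t_j)-e(s))+o(t_j-s)\\
&=(t_j-s)(D(s)-W(s))+o(t_j-s).
\end{align*}
Comparison with \eqref{sharp} gives $d\lambda/dt\le D$ at $s$.

By weak convergence of $\nabla\vt_\tau$, the measures $\|\nabla(\vt_\tau-\vt)\|^2dt$ converge weakly$^*$ to $\lambda-D\,dt$. This limit is nonnegative, and we have just shown that it is singular. So every bounded interval contains compact sets of nearly full measure on which the limit vanishes. The integrals of $\|\nabla(\vt_\tau-\vt)\|^2$ over these sets tend to zero. This gives convergence in measure, and the assertion follows.
\end{proof}

We fix this subsequence and put $N(t)=\liminf_\tau\|\nabla u_\tau(t)\|$. By \eqref{apriori} and Fatou's lemma,
\begin{equation}\label{integrable}
\int_0^\infty(D+N^2)\,dt<\infty .
\end{equation}
Let $\cT$ be the set of $t>0$ such that $N(t)<\infty$ and $(\vt_\tau,\chi_\tau)(t)\to(\vt,\chi)(t)$ in $H^1\times L_1$. It has full measure.

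\section{Intervals of Regularity}
\begin{theorem}\label{local}
Let $(\vt_*,\chi_*)$ be a state, $D_*=\|\nabla\vt_*\|^2$ and $M>0$. There are $\ep\in(0,\ep_1]$ and $r>0$ with the following property. Suppose that $t_0,t_1\in\cT$, $t_0<t_1<t_0+r$, and
$$\|\vt(t_0)-\vt_*\|_{H^1}+\|\chi(t_0)-\chi_*\|_1\le r,\qquad N(t_0)\le M,\qquad D(t_1)\le D_*+1 .$$
Then the solution is strong on $I=(t_0,t_1)$. For $t\in\bar I$ the pair $(\vt,\chi)(t)$ is an $\eta(\ep)$-close state with $\|\nabla(\vt(t)-\vt_*)\|\le2\ep$. Moreover,
$$u\in L_\infty(I;H^1)\cap L_2(I;H^2),\qquad\partial_t\vt\in L_2(I;L_2),\qquad[\nabla\vt]\in L_4(I),$$
and there is $j\in L_2(I;H^1(\Sigma))$ such that, for a.e.\ $t\in I$,
\begin{equation}\label{strongeq}
\Delta\vt=\partial_t\vt+u\cdot\nabla\vt+j\,dx|_{\Gamma(t)} .
\end{equation}
\end{theorem}
Here $j\,dx|_\Gamma$ is the measure $\varphi\mapsto\int_\Sigma j\varphi(x,h)\,dx$.

\begin{proof}
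Let $k_0$ and $k_1$ be the steps containing $t_0$ and $t_1$. We pass to a subsequence along which $\|\nabla u^{k_0}\|\le M+1$. The constants $C$ depend only on the fixed state, its coordinates, $M$ and $\sE^0$. We shall choose, in this order, $M_1\ge D_*+2$ large, $\ep$ small, $r$ small and $\tau$ small.

\medskip\noindent
(a) {\em The velocity.} We test \eqref{ustep} with $-\Delta u^k$ and use \eqref{GT} in the force term. This gives
$$\|\nabla u^k\|^2-\|\nabla u^{k-1}\|^2+\tau\|\Delta u^k\|^2\le C\tau\big(\|u^{k-1}\|_{H^1}^4\|u^k\|_{H^1}^2+D^{k-1}\big).$$
The sum of the terms $\tau D^{k-1}$ is bounded by \eqref{apriori}. So for small $r$, by induction,
\begin{equation}\label{ubound}
\max_{k_0\le k\le k_1}\|u^k\|_{H^1}^2+\sum_{k_0<k\le k_1}\tau\|u^k\|_{H^2}^2\le C .
\end{equation}

\medskip\noindent
(b) {\em The induction.} By \eqref{hoelder} and Lemma \ref{states}, for small $r$ and $\tau$ every step $k\in[k_0,k_1]$ with $D^k\le M_1$ is $\eta(\ep)/2$-close and satisfies
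$$2|(\nabla(\vt^k-\vt_*)|\nabla\vt_*)|\le\ep^2 .$$
For the latter, recall that on bounded sets of $H^1$ convergence in $L_2$ implies weak convergence in $H^1$. We claim that
\begin{equation}\label{claim}
D^k\le D_*+\ep^2,\qquad k_0\le k\le k_1 .
\end{equation}
By the preceding inequality, \eqref{claim} implies $\|\nabla(\vt^k-\vt_*)\|^2\le2\ep^2$. For small $r$ and $\tau$ we have $D^{k_0}\le D_*+\ep^2/2$. Let $k_0<k\le k_1$, and assume \eqref{claim} for the steps $k_0,\dots,k-1$.

\medskip\noindent
(c) {\em There is no jump.} We show that $D^k\le M_1$. Suppose not. Since $D^{k_1}\le M_1$, there is a first index $m\in(k,k_1]$ with $D^m\le M_1$. Put
$$S=(m-k+1)\tau,\qquad Z=\sum_{i=k}^m\tau D^i\ge M_1S/2 .$$
Recall that $D^{k-1}\le C$. By \eqref{estep}, \eqref{ubound} and the Cauchy-Schwarz inequality,
$$\gamma:=\|e^m-e^{k-1}\|_{-1}\le C(S+\sqrt{SZ}).$$
The steps $k-1$ and $m$ are both $\eta(\ep)$-close. Proposition \ref{convex}(ii), with step $k-1$ as the pair with index $0$, and \eqref{bregman} give $\sF^{k-1}-\sF^m\le C\gamma$.

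We now sum \eqref{Fk} and use $|W^i|\le C\sqrt{D^{i-1}}$. This gives $Z\le C(S+\sqrt{SZ})$, hence $Z\le CS$. The constant does not depend on $M_1$ or $\ep$, so we reach a contradiction by fixing $M_1>2C$.

Thus step $k$ is $\eta(\ep)/2$-close. From now on $C$ may depend on $M_1$.

\medskip\noindent
(d) {\em The transported pair.} By \eqref{flow}, $X^k$ tends to the identity in $C^1$ as $\tau\to0$, uniformly in $k$. So $(\tilde\vt,\tilde\chi)$ is $\eta(\ep)$-close and $\|\nabla(\tilde\vt-\vt_*)\|\le2\ep$. We claim that it satisfies the Gibbs-Thomson law up to some $\omega$ with
\begin{equation}\label{omega}
\omega^2\le C\tau^{3/2},\qquad\omega^2\le C\tau^2(1+\|u^k\|_{H^2}).
\end{equation}
Let $Y=\varphi(x)\partial_z$ near the interface. The two terms in \eqref{GTw} are the integrals of $\dv_\Gamma Y$ and of $\tilde\vt\,Y\cdot\nu$ over $X^k(\Gamma^{k-1})$. Pull them back to $\Gamma^{k-1}$ and subtract \eqref{GT} for step $k-1$, with the test field $Y\circ X^k$. Tangent planes, normals and area elements change by $O(|\nabla X^k-I|)$. Hence the defect is at most
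$$C\int_{\Gamma^{k-1}}|\nabla X^k-I|\,\big(|\nabla Y|\circ X^k+|\vt^{k-1}|\,|Y|\circ X^k\big)\le C\|\nabla X^k-I\|_{L_2(\Gamma^{k-1})}\|\varphi\|_{H^1}.$$
Here we used that the trace of $\vt^{k-1}$ is bounded in $L_4$. Now \eqref{omega} follows from \eqref{flow}, \eqref{ubound} and $[\nabla b^k]^2\le C\|u^k\|_{H^1}\|u^k\|_{H^2}$.

\medskip\noindent
(e) {\em The increment is small.} We use the notation of Section 3, with $(\tilde\vt,\tilde\chi)$ as pair $0$ and $(\vt^k,\chi^k)$ as pair $1$, and we put $\tilde D=\|\nabla\tilde\vt\|^2$. By \eqref{EL}, $\delta e=\tau\Delta\vt^k$ and $\gamma\le C\tau$.

Fix a smooth $\vt^\circ$ with $\|\nabla(\vt^\circ-\vt_*)\|\le\ep$. By \eqref{bregman} and direct computation,
\begin{align*}
G_\tau(\vt^k,\chi^k)&=\sF(\tilde\vt,\tilde\chi)-\tfrac\tau2\tilde D+\tfrac\tau2\|\nabla\delta\vt\|^2+\cB_{10},\\
G_\tau(\tilde\vt+\tau\Delta\vt^\circ,\tilde\chi)&=\sF(\tilde\vt,\tilde\chi)-\tfrac\tau2\tilde D+\tfrac\tau2\|\nabla(\tilde\vt-\vt^\circ)\|^2+\tfrac{\tau^2}2\|\Delta\vt^\circ\|^2 .
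\end{align*}
The first number is at most the second. With Proposition \ref{convex}(ii) and \eqref{omega} we obtain, for small $\tau$,
\begin{equation}\label{small}
\tau\|\nabla\delta\vt\|^2+E^2\le C\ep^2\tau .
\end{equation}
In particular $\|\nabla(\vt^k-\vt^\circ)\|\le C\ep$.

\medskip\noindent
(f) {\em The second energy estimate.} We apply Lemma \ref{interp}(ii) with
$$\psi=\tau(\vt^k-\vt^\circ),\qquad f=\delta\vt-\tau\Delta\vt^\circ,\qquad Q=E+C_\ep\tau .$$
Here $C_\ep\ge1$ is large in terms of $\vt^\circ$, and in particular $[\nabla\vt^\circ]^2\le\ep C_\ep$. We have $\|\nabla\psi\|\le C\ep\tau$, and $Q^2\le C\ep^2\tau$ by \eqref{small}. Therefore
\begin{equation}\label{rhoG}
\|\rho\|^2+\tau^2[\nabla\vt^k]^2\le C\ep\tau Q .
\end{equation}
Together with \eqref{I} this gives
\begin{gather*}
\|\rho\|^2+I(\vt^k)\le C\ep Q^2,\\
I(\delta\vt)\le\frac\tau4\|\nabla\delta\vt\|^2+\frac C\tau\|\rho\|^2E\le\frac\tau4\|\nabla\delta\vt\|^2+C\ep Q^2 .
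\end{gather*}
Moreover $I(\tilde\vt)\le I(\vt^k)+I(\delta\vt)$. Testing $\delta e=\tau\Delta\vt^k$ with $\delta\vt$, we find
$$\cB_{10}+\cB_{01}=(\delta\vt|\delta e)=-\frac\tau2\big(D^k-\tilde D+\|\nabla\delta\vt\|^2\big).$$
We apply Proposition \ref{convex}(i) to both terms on the left, and fix $\ep$ so small that $C\ep E^2$ is absorbed. By \eqref{omega},
\begin{equation}\label{second}
D^k-\tilde D+\frac12\|\nabla\delta\vt\|^2+\frac c\tau E^2\le C_\ep\tau(1+\|u^k\|_{H^2}).
\end{equation}

It remains to compare $\tilde D$ with $D^{k-1}$. By \eqref{flow},
\begin{align*}
\tilde D-D^{k-1}&\le C\int_\TT(\tau|\nabla b^k|+\tau^{3/2})|\nabla\tilde\vt|^2\\
&\le C\tau\|\nabla b^k\|_4\|\nabla\vt^k\|_4+C\tau^{3/4}\|\nabla\delta\vt\|^2+C\tau .
\end{align*}
Here $\tau\|\nabla\vt^k\|_4\le CE$ by Lemma \ref{interp}(i), and $\|\nabla b^k\|_4\le C\|u^k\|_{H^2}^{3/4}$ by \eqref{ubound}. We add this to \eqref{second} and write $E_k$ for $E$. After Young's inequality,
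\begin{equation}\label{final}
D^k+\frac c\tau E_k^2\le D^{k-1}+C_\ep\tau\big(1+\|u^k\|_{H^2}^{3/2}\big).
\end{equation}
Summation and \eqref{ubound} give $D^k\le D^{k_0}+C_\ep(r+\tau)^{1/4}$. For small $r$ and $\tau$ this is \eqref{claim}, and the induction is complete.

\medskip\noindent
(g) {\em The limit.} By \eqref{final} and \eqref{rhoG}, the sums $\sum E_k^2/\tau$ and $\sum\tau[\nabla\vt^k]^4$ are bounded independently of $\tau$. Also,
$$\|\vt^k-\vt^{k-1}\|\le E_k+C\tau\|u^k\|_{H^2}.$$
The asserted bounds follow by weak lower semicontinuity.

All these steps lie in one set $\cS_{M'}$. By Lemma \ref{states} and the uniform convergence of $e_\tau$, the graphs converge in $C^1$, uniformly in time, to a continuous family. Let $j$ be a weak limit of $\rho/\tau$ in $L_2(I;H^1(\Sigma))$. By \eqref{layer}, the equation $\Delta\vt^k=(\delta\vt+\delta\chi)/\tau$ converges to \eqref{strongeq}. Finally, \eqref{weak} gives $\partial_t\chi+u\cdot\nabla\chi=j\,dx|_\Gamma$ and $\partial_tu\in L_2(I;L_2)$.
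\end{proof}

\section{Smoothness}
\noindent{\bf 1. Regularity at a fixed time.}
\begin{lemma}\label{fixed}
In the situation of Theorem \ref{local}, for a.e.\ $t\in I$,
\begin{equation}\label{X1}
u\in H^2(\TT),\quad\Gamma\in H^{7/2},\quad\vt\in H^2(\TT\setminus\Gamma),\quad\jump{\partial_\nu\vt}\in H^1(\Gamma).
\end{equation}
\end{lemma}
\begin{proof}
For a.e.\ $t$ we have $\Delta\vt=f+j\,dx|_\Gamma$ with $f\in L_2$ and $j\in H^1$. As in Lemma \ref{interp}(i) this gives $\nabla\vt\in L_4$, so $\vt$ is H\"older continuous. By Schauder theory for the curvature equation, $\Gamma$ is of class $C^{2,\alpha}$ for some $\alpha>0$. Regularity for transmission problems then gives the assertions on $\vt$. The curvature is now in $H^{3/2}(\Gamma)$, and hence $\Gamma\in H^{7/2}$.
\end{proof}

\noindent{\bf 2. A smooth local solution.}
\begin{proposition}\label{smooth}
Let $(\vt_*,\chi_*)$ be a state and $u_*$ a solenoidal field, satisfying \eqref{X1}. Then \eqref{model} has a solution with these data on some interval $[0,t']$, which is smooth on $(0,t')$. After transformation to the fixed interface $\Sigma$, it is continuous on $[0,t']$ in the spaces \eqref{X1}.
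\end{proposition}
\begin{proof}
We use the following result of Lunardi \cite[Theorem 8.1.1 and Section 8.3]{Lun}. Let $X_1\hookrightarrow X_0$ be densely embedded Banach spaces, and let $\cG$ be a $C^\infty$-map from a neighborhood of $y_*\in X_1$ into $X_0$. Suppose that $\cG'(y_*)$, with domain $X_1$, generates an analytic semigroup on $X_0$. Then $\dot y=\cG(y)$, $y(0)=y_*$, has a local solution
$$y\in C([0,t'];X_1)\cap C^1([0,t'];X_0)\cap C^\infty((0,t'];X_1).$$

(a) {\em The evolution equation.} In the coordinates of Section 3 put
$$\Phi_h(x,z)=(x,z+\zeta(z)h(x)).$$
Here $\zeta$ is a cutoff in $(-a,a)$, equal to $1$ near $0$, with $|\zeta'|\le2/a$. Let $T_hu=(\operatorname{adj}\nabla\Phi_h)\,u\circ\Phi_h$ be the Piola transform. For $h\in H^{13/4}(\Sigma)\subset C^2(\Sigma)$ it is an automorphism of $L_{2,\sigma}$ and of $H^2_\sigma$.

Let ${\sf k}(h)$ be the $L_2$-gradient of $\sP$, so that the Gibbs-Thomson law reads $\vt(x,h)={\sf k}(h)$. Fix $\kappa$ so large that the symmetric operator $L={\sf k}'(h_*)+\kappa:H^1\to H^{-1}$ is positive definite. Then $h\mapsto{\sf k}(h)+\kappa h$ is a local diffeomorphism from $H^{7/2}$ to $H^{3/2}$ near $h_*$. We take as unknowns
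$$v=T_hu,\qquad\Theta=\vt\circ\Phi_h+\kappa\zeta h,\qquad w={\sf k}(h)+\kappa h,$$
and regard $h$ as a function of $w$. The Gibbs-Thomson law becomes the linear condition $w=\Theta|_\Sigma$. Set
\begin{align*}
X_0&=L_{2,\sigma}(\TT)\times L_2(\TT)\times H^{-1}(\Sigma),\\
X_1&=\{(v,\Theta,w):\ v\in H^2_\sigma,\ \Theta\in H^1(\TT)\cap H^2(\TT\setminus\Sigma),\\
&\hspace{3.2cm}\jump{\partial_z\Theta}\in H^1(\Sigma),\ w=\Theta|_\Sigma\}.
\end{align*}
The Stefan condition reads $\dot h=\mathcal V$, where
$$\mathcal V=v^z|_\Sigma+A(x,h,\nabla h)^2\jump{\partial_z\Theta}\in H^1(\Sigma)$$
and $v^z$ is the $z$-component of $v$. Let $\mathbb P$ be the Helmholtz projection and $\xi=\zeta\mathcal V(1+\zeta'h)^{-1}\partial_z$. Then \eqref{model} takes the form
\begin{equation}\label{abstract}
\left\{\begin{aligned}
\dot v&=T_h\mathbb P(\Delta u-u\cdot\nabla u-\chi\nabla\vt)+\xi\cdot\nabla v-v\cdot\nabla\xi+v\dv\xi\\
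\dot\Theta&=(\Delta\vt-u\cdot\nabla\vt)\circ\Phi_h+\zeta\mathcal V\,\big((\partial_z\vt)\circ\Phi_h+\kappa\big)\\
\dot w&=({\sf k}'(h)+\kappa)\mathcal V,
\end{aligned}\right.
\end{equation}
where $\Delta\vt$ is taken in each phase separately.

The right hand side is a smooth function of $(h,y)\in H^{13/4}\times X_1$ with values in $X_0$, where $y=(v,\Theta,w)$. Indeed, by the chain rule it consists of products of derivatives of $y$ with smooth functions of $h$ and its derivatives. Moreover, $T_h\mathbb PT_h^{-1}$ is the orthogonal projection onto $L_{2,\sigma}$ for an inner product which depends smoothly on $h\in C^1$. So \eqref{abstract} defines a smooth map $\cG$, and $y_*\in X_1$ by \eqref{X1}.

(b) {\em The linearization.} The contributions to $\cG'(y_*)$ from the variation of $h$ are compact from $X_1$ to $X_0$, since $H^{7/2}$ embeds compactly in $H^{13/4}$. The contributions of $v^z|_\Sigma$ and of the first order terms in $v$ and $\Theta$ are compact as well. This includes the product $\mathcal V\partial_z\vt$, both of whose factors map compactly into $L_4$.

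What remains is triangular, because $\xi$ enters the first equation. The first diagonal block is $T_{h_*}\Delta T_{h_*}^{-1}$, which generates an analytic semigroup on $L_{2,\sigma}$. With $\Phi=\Phi_{h_*}$, the second block is
$$(\Theta,w)\mapsto\big((\Delta(\Theta\circ\Phi^{-1}))\circ\Phi,\ L(A^2\jump{\partial_z\Theta})\big).$$
Give $L_2\times H^{-1}$ the inner product $\int\Theta\Theta'\det\nabla\Phi+\langle L^{-1}w,w'\rangle$. Integration by parts shows that the second block is the negative of the self-adjoint operator associated with the closed, densely defined form
$$\|\nabla(\Theta\circ\Phi^{-1})\|^2\quad\text{on}\quad\{(\Theta,\Theta|_\Sigma):\Theta\in H^1(\TT)\}.$$
Its domain is the one prescribed in $X_1$, by regularity for transmission problems. Relatively compact perturbations preserve the generation of analytic semigroups. Hence Lunardi's theorem applies. Since ${\sf k}'(h)+\kappa$ is injective, the last equation in \eqref{abstract} gives back $\dot h=\mathcal V$.

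(c) {\em Spatial regularity.} Suppose that, for $t>0$, the functions $u\circ\Phi_h$ and $\vt\circ\Phi_h$ are smooth in time with values in $H^m(\TT\setminus\Sigma)$. This is true for $m=2$. By the Gibbs-Thomson law, $h$ is then smooth in time with values in $H^{m+3/2}$, and so is $\dot h$.

Thus $\vt$ solves an elliptic transmission problem with right hand side piecewise in $H^{m-1}$ and flux jump in $H^{m-1/2}$. Likewise, by \eqref{weak}, $u$ solves a stationary Stokes system with right hand side piecewise in $H^{m-1}$. We apply elliptic regularity to the transformed problems and to their time derivatives. This gives the statement with $m+1$ in place of $m$. By induction the solution, including the pressure, is smooth.
\end{proof}

\noindent{\bf 3. Uniqueness.}
\begin{proposition}\label{unique}
Suppose that Theorem \ref{local} applies with $(\vt_*,\chi_*)=(\vt,\chi)(t_0)$, and that \eqref{X1} holds at $t_0$. Then the weak solution is smooth on $(t_0,t_0+t')$ for some $t'>0$.
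\end{proposition}
\begin{proof}
Let $(\hat u,\hat\vt,\hat\chi)$ be the solution from Proposition \ref{smooth}, started at $t_0$ with the same data. It is continuous in $H^1$. So for a short time both solutions satisfy the hypotheses of Proposition \ref{convex}(ii), with $\omega=0$. The quantities $\|\hat u\|_{H^2}$, $\|\hat e\|_\infty$, $[\nabla\hat\vt]$ and $\|\hat h\|_{C^2}$ are bounded. We use the notation of Section 3 with $\delta e=e-\hat e$, and we set
$$g=-\nabla\Delta^{-1}\delta e,\qquad\delta u=u-\hat u,\qquad\varphi=(I-\Delta)^{-1}\delta u,\qquad\beta=\|\varphi\|_{H^1}.$$

The first equation in \eqref{weak} gives
$$\frac12\frac d{dt}\gamma^2+(\delta\vt|\delta e)=\int_\TT\nabla u:g\otimes g+(\hat e\,\delta u|g).$$
By \eqref{bregman}, Proposition \ref{convex}(ii) and Lemma \ref{interp}(i), this implies
\begin{equation}\label{u1}
\frac12\frac d{dt}\gamma^2+cE^2\le C(1+[\nabla\vt]^4)\gamma^2+C\|u\|_{H^2}\gamma E+C\gamma\|\delta u\| .
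\end{equation}

Next we test the difference of the momentum equations with $\varphi$. Let
$$n_h\varphi=\varphi^z(x,h)-\varphi^x(x,h)\cdot\nabla h$$
be the flux density of $\varphi$ through the graph of $h$. By the Gibbs-Thomson law, the difference of the forces is
$$(\chi\nabla\vt-\hat\chi\nabla\hat\vt|\varphi)=(\sP'(h)-\sP'(\hat h))\,n_{\hat h}\varphi+\int_\Sigma\vt(x,h)(n_h\varphi-n_{\hat h}\varphi)\,dx .$$
The first term is at most $CE([\varphi]+[\nabla\varphi])$, because $\hat h$ is bounded in $C^2$. In the second term the trace of $\vt$ is bounded in $L_4$, and
$$|n_h\varphi-n_{\hat h}\varphi|\le C|\rho|\sup_{|z|\le a/2}(|\varphi|+|\nabla\varphi|)+C|\varphi(x,\hat h)|\,|\nabla\rho|.$$
By \eqref{GN}, both terms are therefore at most $CE(\beta\|\delta u\|)^{1/2}$. Hence
\begin{equation}\label{u2}
\frac12\frac d{dt}\beta^2+\|\delta u\|^2\le\beta^2+C(1+\|u\|_{H^2})\beta\|\delta u\|+CE(\beta\|\delta u\|)^{1/2}.
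\end{equation}
We add \eqref{u1} and \eqref{u2} and use Young's inequality, to obtain
$$\frac d{dt}(\gamma^2+\beta^2)\le C\big(1+\|u\|_{H^2}^2+[\nabla\vt]^4\big)(\gamma^2+\beta^2).$$
The coefficient is integrable by Theorem \ref{local}. Thus $u=\hat u$ and $e=\hat e$, and then $E=0$ by \eqref{u1}.
\end{proof}

\noindent{\bf 4. Proof of Theorem \ref{main}.}
Convergence to a weak solution is Proposition \ref{exist}. Passing to further subsequences does not change a given limit, so all the results above apply to every limit of the scheme.

\smallskip\noindent{\bf (i)}
We use the following observation twice. Suppose that a.e.\ $t>0$ is the left endpoint of an interval contained in an open set $O$. Then $O$ has full measure. Indeed, the intervals belonging to those $t$ which lie outside $O$ are pairwise disjoint, so there are only countably many such $t$.

If $t_0\in\cT$ is a Lebesgue point of $D$, there are $t_1\in\cT$ with $t_1>t_0$, arbitrarily close to $t_0$, such that $D(t_1)\le D(t_0)+1$. So Theorem \ref{local} applies with $(\vt_*,\chi_*)=(\vt,\chi)(t_0)$. By the observation and Lemma \ref{fixed}, \eqref{X1} holds at a.e.\ time. Hence Proposition \ref{unique} applies at a.e.\ $t_0$. Let $\mathcal R$ be the union of all open intervals on which the solution is smooth. By the observation, it has full measure.

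\smallskip\noindent{\bf (ii)}
Suppose there are times $s_i\to\infty$, none of which has a neighborhood on which the solution is strong. By \eqref{integrable} we find $t_0^i<s_i<t_1^i$ in $\cT$ such that
$$t_1^i-t_0^i\to0,\qquad D(t_0^i)+D(t_1^i)+N(t_0^i)\to0 .$$
By Lemma \ref{states}, a subsequence of the states at $t_0^i$ converges to a state $(\vt_*,\chi_*)$ with constant temperature, and the temperatures converge in $H^1$. The number $r$ in Theorem \ref{local} does not depend on $t_0$. So for large $i$ the solution is strong on $(t_0^i,t_1^i)$, a contradiction. \qed

\begin{remarks}
(a) A smooth solution of \eqref{model} which breaks down at a finite time $t_*$ can be continued to a global weak solution which is smooth at almost every time. Indeed, by the energy bound and \eqref{weak}, $u$ and $e$ have weak limits at $t_*$. Along a sequence of times $\chi$ converges in $L_1$. The limits satisfy \eqref{data} and have energy at most $\sE(t_*-)$, so Theorem \ref{main} applies to them.

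\smallskip\noindent
(b) We make no assertion about uniqueness of the weak solutions, or about the Hausdorff dimension of the exceptional set. On $(T_*,\infty)$ we have shown that the solution is strong throughout, and smooth outside a closed null set.

\smallskip\noindent
(c) Theorem \ref{main} does not cover the general constitutive laws of \cite{PSSS,PSZ}. For these the entropy controls only a weighted norm of the temperature gradient, and the latent heat may degenerate. Our proof also uses that the material constants agree in the two phases and that there is no outer boundary.
\end{remarks}

{\small
\begin{thebibliography}{99}
\bibitem{Luc} S.~Luckhaus, Solutions for the two-phase Stefan problem with the Gibbs-Thomson law for the melting temperature. {\em European J. Appl. Math.} {\bf 1} (1990), 101--111.
\end{thebibliography}

}
\end{document}
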